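\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Prescribed spectral multiplicities]{A short construction of weakly
mixing actions with prescribed spectral multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solomko proved that the sets $\{p,q,pq\}$, $\{p,q,r,pq,pr,qr,pqr\}$, etc.\
are the sets of spectral multiplicities of weakly mixing actions of
$\R^\ell$ and of every countably infinite Abelian group. We give a short
self-contained proof, based on one explicit map and one Fourier expansion.
The same proof realizes every nonempty set of positive integers, for every
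non-compact locally compact second countable Abelian group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact second countable Abelian group and $(X,\mu)$ a
standard probability space. An \emph{action} is a continuous homomorphism
$T\colon G\to\Aut(X,\mu)$. Here $\Aut(X,\mu)$ carries the weak topology, that
is, the strong topology of the operators $f\mapsto f\circ R$ on $L^2(X)$.
The Koopman representation $U_T(g)f=f\circ T_{-g}$ on the functions of mean
zero has a spectral decomposition
\begin{equation}\label{spectral}
L^2_0(X)=\int_{\widehat G}^{\oplus}\mathcal H_\omega\,d\sigma(\omega),
\end{equation}
where $\sigma$ is a measure of maximal spectral type. Let $\M(T)$ be the set
of essential values of $\dim\mathcal H_\omega$. The action is \emph{weakly
mixing} if $U_T$ has no eigenvector in $L^2_0(X)$. For subsets $E,F$ of
$\N=\{1,2,\dots\}$, put $E\diamond F=E\cup F\cup EF$.

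\begin{theorem}[Solomko \cite{So}]\label{old}
Let $G$ be a countably infinite discrete Abelian group or $\R^\ell$,
$\ell\ge1$. For every finite or infinite sequence $p_1,p_2,\dots$ of positive
integers there is a weakly mixing $G$-action $T$ with
$\M(T)=\{p_1\}\diamond\{p_2\}\diamond\cdots$.
\end{theorem}

\subsection*{Previous results}
For $G=\Z$, Theorem~\ref{old} is due to Ryzhikov \cite{Ry}. It builds on
Ageev's realization of the singletons $\{p\}$ \cite{Ag}. Other sets known to
be realizable for $\Z$ include all sets containing $1$ \cite{KwL}, all sets
containing $2$ \cite{KaL,Da2}, the sets $pF$ with $1\in F$ \cite{Da1}, and
certain sets arising from Cartesian powers; see the surveys \cite{Da3,KL}.
Sets containing $1$ or $2$ were realized for flows in \cite{DL}. Danilenko and
Solomko \cite{DS} realized the singletons for a wide class of Abelian groups.

The only proof of Theorem~\ref{old} in full that I know is that of \cite{So}.
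It starts from the theorem of \cite{DS}, which uses generic actions of an
auxiliary non-Abelian group and the Rokhlin lemma for that group. It then
produces weak operator limits by $(C,F)$-constructions and Poisson
suspensions, and uses them to control tensor products. The group $\R^\ell$
and the discrete groups are treated separately, the latter in three subcases.

\subsection*{What is new}
We give a direct proof that needs none of these tools and has no case
distinctions. It does not use the special form of the set, so it proves more.

\begin{theorem}\label{main}
Let $G$ be a non-compact locally compact second countable Abelian group. For
every nonempty $E\subset\N$ there is a weakly mixing $G$-action $T$ with
$\M(T)=E$.
\end{theorem}

Theorem~\ref{old} is the case $E=\{p_1\}\diamond\{p_2\}\diamond\cdots$.
Theorem~\ref{main} also answers problem (Pr) of \cite{So}, which asks which
subsets of $\N$ are realizable. To my knowledge it is new even for $G=\Z$,
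where the problem is listed as open in \cite{Da3}.

We use only textbook facts: the spectral theorem, Pontryagin duality, Baire's
theorem in $\widehat G$, Kolmogorov's extension theorem and the completeness
of $\Aut(X,\mu)$. No earlier realization theorem is used.

\subsection*{The idea}
A compact Abelian group acting by translation on $m$ copies of itself has
multiplicity $m$, but for $m>1$ the action is not ergodic. We exhibit this
system as a factor of another one of the same kind, in such a way that each
new copy covers the whole old space. In the inverse limit the invariant
functions disappear and the multiplicity survives. The limit carries an action
of an increasing union of compact groups, and we map $G$ densely into the
closure of this union.

The model with $m$ copies of a compact group appears in \cite{DS}. Dense
homomorphisms between locally compact groups are used to transfer
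multiplicities in \cite{DL,So}. The fast convergence argument in
Lemma~\ref{dense} is in the spirit of Rolewicz \cite{Ro} and of Anosov and
Katok \cite{AK}.

\section{Dense homomorphisms}

Fix $G$ as in Theorem~\ref{main}, and let $\T$ be the unit circle.

\begin{lemma}\label{dense}
There is a nontrivial closed subgroup $D\subset\T$ with the following
property. Let $P$ be an Abelian group with a complete invariant metric $d$,
and let $\rho_1,\rho_2,\ldots\colon D\to P$ be continuous homomorphisms whose
images generate a dense subgroup. Then there is a continuous homomorphism
$T\colon G\to P$ with dense image.
\end{lemma}

\begin{proof}
For $r\in\Z$ consider the closed subgroup
$O_r=\{\xi\in\widehat G:\xi^r=1\}$. Since $O_r\cap O_s\subset O_{r-s}$, the
integers $r$ for which $O_r$ is open form a subgroup $q\Z$, $q\ge0$. As $G$ is
not compact, $\widehat G$ is not discrete, so $q\ne1$. Put
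$D=\{z\in\T:z^q=1\}$; thus $D=\T$ if $q=0$.

If $r\notin q\Z$, every coset of $O_r$ is nowhere dense. So by Baire's
theorem, given $\xi_1,\dots,\xi_{n-1}\in O_q$, every neighbourhood of $1$
contains some $\xi_n\in O_q$ with
\[
\xi_n^r\notin\langle\xi_1,\dots,\xi_{n-1}\rangle
\qquad\text{for all }r\notin q\Z .
\]
For characters chosen successively in this way, a relation
$\xi_1^{r_1}\cdots\xi_n^{r_n}=1$ forces all $r_i\in q\Z$. By duality,
$(\xi_1,\dots,\xi_n)\colon G\to D^n$ has dense image. Hence
\[
T_n(g)=\rho_1(\xi_1(g))\cdots\rho_n(\xi_n(g))
\]
has dense image in the compact group $P_n=\rho_1(D)\cdots\rho_n(D)$.

Fix compact sets $K_n$ whose interiors cover $G$, and let $C_0=\varnothing$.
Having chosen $\xi_1,\dots,\xi_n$, take a compact set
$C_n\supset C_{n-1}\cup K_n$ such that $T_n(C_n)$ is $2^{-n}$-dense in $P_n$.
Then take $\xi_{n+1}$ as above and so close to $1$ that
$d(T_{n+1},T_n)\le2^{-n-1}$ on $C_n$. The maps $T_n$ converge locally
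uniformly to a continuous homomorphism $T$, and $d(T,T_n)\le2^{-n}$ on $C_n$.
So every point of $P_n$ is within $2^{1-n}$ of $T(G)$. Since the $P_n$
increase and have dense union, $T(G)$ is dense.
\end{proof}

\section{The construction}

Write $E=\{m_1,m_2,\dots\}$ as an infinite list, with repetitions allowed.
Let $B=D^{\N}$, written additively. Its Haar measure is non-atomic, so there
are Borel maps $\phi_k\colon B\to\{1,\dots,2m_k\}$ that take all values with
equal probability.

Let $S$ be the set of finite words of integers, including the empty word
$\varnothing$. Residues modulo $m$ are written in words as $0,\dots,m-1$.
Since $S$ is countable, we can regroup the coordinates of $D^\N$ to fix an
isomorphism of compact groups
\[
B\to B^S,\qquad b\mapsto(b^s)_{s\in S}.
\]
If $b$ is Haar distributed, its components $b^s$ are independent and Haar
distributed.

Put $A=B^{\N}$ and $Z=\bigl(\prod_{k\ge1}\Z/m_k\Z\bigr)\times A$, and let
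$\nu$ be the Haar measure of $Z$. For $z=(j,a)\in Z$, call $(j_k,a_k)$ the
$k$th \emph{block} of $z$. For $y\in A$ write $z+y=(j,a+y)$. Define a Borel map
$\pi\colon Z\to Z$, $\pi(j,a)=(j',a')$, by
\begin{equation}\label{pi}
c_k=\phi_k(a_k^{\varnothing}),\qquad
j'_k=j_k+c_k,\qquad
a'_k=a_k^{(j'_1,\dots,j'_{k-1},\,c_1,\dots,c_k)} .
\end{equation}
It has the following two properties.

\begin{itemize}
\item[(P1)] The $k$th block of $\pi(z)$ depends only on the first $k$ blocks
of $z$. If $a_k$ is Haar distributed and all other coordinates of $z$ are
fixed, then $(j'_k,a'_k)$ is Haar distributed on $\Z/m_k\Z\times B$.

\item[(P2)] Define a continuous homomorphism $\iota\colon A\to A$ by
$(\iota y)_k^\varnothing=0$ and $(\iota y)_k^s=y_k$ for $s\neq\varnothing$.
Then $\pi(z+\iota y)=\pi(z)+y$.
\end{itemize}

For (P1), note that $j'_k$ is a uniformly distributed function of
$a_k^\varnothing$, and that once $a_k^\varnothing$ is given, $a'_k$ is a fixed
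component $a_k^s$ with $s\ne\varnothing$. For (P2), note that adding $\iota y$
changes neither $c$ nor $j'$. By (P1) and induction on $k$, the first $k$
blocks of $\pi(z)$ are jointly Haar distributed when $z$ is. So $\pi$
preserves $\nu$.

Let $(X,\mu)$ be the natural extension of $\pi$. That is,
\[
X=\{(z_0,z_1,\dots): z_n\in Z,\ \pi(z_{n+1})=z_n\text{ for all }n\},
\]
and $\mu$ is the unique probability measure under which every $z_n$ has law
$\nu$. It exists by Kolmogorov's theorem. For $f\in L^2(Z)$ let
$f^{(n)}\in L^2(X)$ be the function $f(z_n)$. These functions are dense in
$L^2(X)$, and
\begin{equation}\label{lift}
f^{(n)}=(f\circ\pi^r)^{(n+r)}\qquad(n,r\ge0).
\end{equation}

A point of $X$ is determined by any tail of its coordinates. So by (P2), for
each $n\ge0$ the rule
\[
\tau_n(y)\colon\quad z_{n+r}\mapsto z_{n+r}+\iota^r y\qquad(r\ge0)
\]
defines an action $\tau_n$ of $A$ on $X$. It preserves the law of each
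$z_{n+r}$, hence it preserves $\mu$. It is continuous because translation is
continuous in $L^2(Z)$. Since $\tau_n(y)=\tau_{n+1}(\iota y)$, the groups
$\tau_n(A)$ increase. Let $P$ be the closure of their union in $\Aut(X,\mu)$.
It is an Abelian group.

The standard complete metric on $\Aut(X,\mu)$ is
\[
d(R,R')=\sum_i2^{-i}\bigl(\mu(RQ_i\triangle R'Q_i)
+\mu(R^{-1}Q_i\triangle R'^{-1}Q_i)\bigr),
\]
where $(Q_i)$ is dense in the measure algebra. It is invariant on $P$ because
$P$ is Abelian. The group $A$ is a countable power of $D$, and the images of
its coordinate copies of $D$ under all the $\tau_n$ generate a dense subgroup
of $P$. Lemma~\ref{dense} therefore gives
\[
\text{an action }T\colon G\to P\text{ with dense image.}
\]
We show that every such $T$ satisfies Theorem~\ref{main}.

\section{The Fourier expansion}

Every nontrivial character of $A$ is uniquely of the form
$\chi(a)=\chi_1(a_1)\cdots\chi_k(a_k)$ with $\chi_i\in\widehat B$ and
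$\chi_k\ne1$. Call $k$ the \emph{level} of $\chi$. For $\chi$ of level $k$,
$v\in\prod_{i<k}\Z/m_i\Z$ (an empty tuple if $k=1$) and $t\in\Z/m_k\Z$, put
\[
f_{\chi,v,t}(j,a)=\one[(j_1,\dots,j_k)=(v,t)]\;\chi(a).
\]
For fixed $k$ these functions have squared norm $1/(m_1\cdots m_k)$. They form
an orthogonal basis of the space $N_k\subset L^2(Z)$ of functions that depend
only on the first $k$ blocks and have integral zero in the variable $a_k$.
Also,
\begin{equation}\label{eigen}
f_{\chi,v,t}^{(n)}\circ\tau_n(y)=\chi(y)\,f_{\chi,v,t}^{(n)}\qquad(y\in A).
\end{equation}

\begin{lemma}\label{fourier}
Let $r\ge1$. For each pair $(\chi,v)$ there is a set $\Psi_r(\chi,v)$ of
characters of the same level as $\chi$ such that, in $L^2(Z)$,
\begin{equation}\label{exp}
f_{\chi,v,t}\circ\pi^r
=\sum_{\psi\in\Psi_r(\chi,v)}\alpha_\psi\,f_{\psi,\,v_\psi,\,t-t_\psi}
\qquad\text{for all }t.
\end{equation}
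Here $\alpha_\psi,v_\psi,t_\psi$ do not depend on $t$, and
$|\alpha_\psi|\le2^{-r}$. For fixed $r$, the sets $\Psi_r(\chi,v)$ are
pairwise disjoint.
\end{lemma}

\begin{proof}
Let $r=1$, and let $k$ be the level of $\chi$. Split according to the value of
$c=(c_1,\dots,c_k)$ in \eqref{pi}, and write
$s_i=(v_1,\dots,v_{i-1},c_1,\dots,c_i)$. Then $f_{\chi,v,t}(\pi(j,a))$ equals
\[
\sum_c\one[(j_1,\dots,j_k)=(v,t)-c]\cdot
\one[\phi_i(a_i^\varnothing)=c_i\text{ for all }i\le k]\cdot
\prod_{i\le k}\chi_i(a_i^{s_i}).
\]
Expand the second indicator in a Fourier series
$\sum_\eta\alpha_{c,\eta}\,\eta(a_1^\varnothing,\dots,a_k^\varnothing)$ on
$B^k$. It is the indicator of a set of measure at most $1/2$, so
$|\alpha_{c,\eta}|\le1/2$. We get a sum of the form \eqref{exp}, indexed by
$(c,\eta)$, with the characters
\[
\psi(a)=\eta(a_1^\varnothing,\dots,a_k^\varnothing)
\prod_{i\le k}\chi_i(a_i^{s_i})
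\]
of level $k$, and with $\alpha_\psi=\alpha_{c,\eta}$,
$v_\psi=v-(c_1,\dots,c_{k-1})$ and $t_\psi=c_k$.

The character $\psi$ determines $(\chi,v,c,\eta)$. Indeed,
$\chi=\psi\circ\iota$. Since $\chi_k\ne1$, the word $s_k=(v,c)$ is the only
nonempty word $s$ such that $\psi$ depends on $a_k^s$. The formula for $\psi$
then gives $\eta$. So no $\psi$ occurs twice, either in one sum or in the sums
for two different pairs $(\chi,v)$. This proves the case $r=1$.

To pass from $r$ to $r+1$, compose \eqref{exp} with $\pi$ and apply the case
$r=1$ to each term. The coefficients multiply and the shifts of $t$ add.
Distinct $\psi$ give disjoint sets $\Psi_1(\psi,v_\psi)$, so again no
character occurs twice.
\end{proof}

By \eqref{lift} and \eqref{eigen}, formula \eqref{exp} is the expansion of
$f_{\chi,v,t}^{(n)}$ into eigenfunctions of $\tau_{n+r}$, with one term for
each eigencharacter $\psi\in\Psi_r(\chi,v)$.

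\section{Proof of Theorem \ref{main}}

Below, cyclic subspaces, invariant subspaces and spectral measures refer
to $U_T$.

\smallskip
\noindent\textbf{Step 1.}
\emph{The spaces $N_k^{(n)}=\{f^{(n)}:f\in N_k\}$ increase with $n$, and
together they span a dense subspace of $L^2_0(X)$.}

Let $F_k\subset L^2(Z)$ consist of the functions of the first $k$ blocks whose
integral over the whole $k$th block is zero. Then
$L^2_0(Z)=\bigoplus_{k\ge1}F_k$ and $N_k\subset F_k$. By (P1), $f\in F_k$
implies $f\circ\pi\in N_k$. Hence
$N_k^{(n)}\subset F_k^{(n)}\subset N_k^{(n+1)}$, and both claims follow.

\smallskip
\noindent\textbf{Step 2.}
\emph{Fix $n$ and $(\chi,v)$, with $\chi$ of level $k$. The $m_k$ vectors
$h_t=f_{\chi,v,t}^{(n)}$ generate pairwise orthogonal cyclic subspaces and
have a common spectral measure $\sigma^{(n)}_{\chi,v}$.}

For $R=\tau_{n+r}(y)$ with $r\ge1$, Lemma~\ref{fourier} gives
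\[
\langle h_t\circ R,h_{t'}\rangle
=\frac{\delta_{t,t'}}{m_1\cdots m_k}
\sum_{\psi\in\Psi_r(\chi,v)}|\alpha_\psi|^2\psi(y)
=\delta_{t,t'}\,\langle h_0\circ R,h_0\rangle .
\]
Such $R$ are dense in $P$. So the first and last expressions agree for all
$R\in P$, and in particular for $R=T_{-g}$, $g\in G$. This is the claim.

\smallskip
\noindent\textbf{Step 3.}
\emph{For fixed $n$, the measures $\sigma^{(n)}_{\chi,v}$ are pairwise
singular.}

Let $h=f^{(n)}_{\chi,v,0}$ and $h'=f^{(n)}_{\chi',v',0}$, where
$(\chi,v)\ne(\chi',v')$. Suppose that their spectral measures are not
singular. Then some bounded operator $W$ commuting with $U_T$ satisfies
$\langle Wh,h'\rangle\ne0$. (In \eqref{spectral}, take the rank one partial
isometry that sends $h(\omega)$ to a positive multiple of $h'(\omega)$ where
both are nonzero, and take $0$ elsewhere.)

Since $T(G)$ is dense in $P$, the operator $W$ commutes with $\tau_{n+1}$ and
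so preserves its eigenspaces. Thus $Wh$ has components only at the
eigencharacters in $\Psi_1(\chi,v)$, while $h'$ has components only at those in
$\Psi_1(\chi',v')$. These sets are disjoint, so $\langle Wh,h'\rangle=0$, a
contradiction.

\smallskip
\noindent\textbf{Step 4.} $\M(T)=E$.

Let $H_{k,n}$ be the smallest closed invariant subspace containing
$N_k^{(n)}$. In \eqref{spectral} it is a direct integral of subspaces
$H_{k,n}(\omega)\subset\mathcal H_\omega$. For almost every $\omega$:
\begin{itemize}
\item each $H_{k,n}(\omega)$ has dimension $0$ or $m_k$, by Steps 2 and 3;
\item for each $n$, it is nonzero for at most one $k$, by Step 3;
\item these spaces increase with $n$ and together span a dense subspace of
$\mathcal H_\omega\ne0$, by Step 1.
\end{itemize}
Hence there is exactly one $k$ such that $H_{k,n}(\omega)\ne0$ for some $n$,
and $\dim\mathcal H_\omega=m_k$ for this $k$. Every $k$ occurs on a set of
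positive measure, because $H_{k,0}\ne0$. Therefore
$\M(T)=\{m_1,m_2,\dots\}=E$.

\smallskip
\noindent\textbf{Step 5.} \emph{$T$ is weakly mixing.}

Suppose that $e\in L^2_0(X)$ is a unit eigenvector of $U_T$. By density, the
line through $e$ is invariant under $P$, so $e$ is an eigenfunction of every
$\tau_{n+r}$. It is therefore orthogonal to all but at most one term in the
expansion of $f_{\chi,v,t}^{(n)}$ given by Lemma~\ref{fourier}. Hence
$|\langle f_{\chi,v,t}^{(n)},e\rangle|\le2^{-r}$ for every $r\ge1$. So $e$ is
orthogonal to every $N_k^{(n)}$, contradicting Step 1.

This proves Theorem~\ref{main}, and with it Theorem~\ref{old}. \qed

\end{document}
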